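\documentclass[11pt,a4paper]{article}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[fleqn]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\K}{{\mathbb{K}}}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title{The Diophantine Exponents of Computable Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Mathematics Subject Classification: Primary: 11J82, 11J13. Secondary: 03D78, 03D15.

\bigskip \bigskip

Let $x$ be a real number and $n$ a positive integer. Mahler's exponent $w_n(x)$, Koksma's exponent $w_n^*(x)$ and the simultaneous exponent $\lambda_n(x)$ are the suprema of the real numbers $z$ for which, respectively,
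\[
0<|P(x)|<H(P)^{-z},\qquad 0<|x-\alpha|<H(\alpha)^{-z-1},\qquad 0<\max_{1\le j\le n}\|qx^j\|<q^{-z}
\]
has infinitely many solutions in integer polynomials $P$ of degree at most $n$, in algebraic numbers $\alpha$ of degree at most $n$, and in positive integers $q$. Here $H(P)$ is the largest absolute value of a coefficient of $P$, $H(\alpha)$ is the height of the minimal polynomial of $\alpha$ over $\Z$, and $\|\cdot\|$ is the distance to the nearest integer. The irrationality exponent of $x$ is $w_1(x)+1$. At an algebraic number all these exponents are determined by its degree, so we consider only transcendental numbers. They satisfy $n\le w_n(x)\le w_{n+1}(x)$ and $w_n^*(x)\le w_n(x)$ \citep[see][Chapter~3]{Bug04}.

For a single $n$, every value in $[n,\infty]$ is taken by $w_n^*$ \citep{BS70} and by $w_n$ \citep{Ber83}. To prescribe these exponents in all degrees at once is the Main Problem of \citet{Bug04}. The method by which \citet{Sch70} constructed $T$-numbers does so for sequences subject to further growth conditions; see \citet{Bak76} and \citet[Chapter~7]{Bug04}. Recently, \citet{LH26} gave explicit numbers with $w_n=w_n^*=n$ for $n<m$ and $w_m=\infty$, and \citet{SKTO26} determined the joint values of $w_2$, $w_2^*$ and $\lambda_2$.

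A real number is computable if some algorithm produces rational approximations to it of any requested accuracy. Much more restrictively, it is \emph{computable in real time} in base $b$ if a multitape Turing machine writes the first $N$ digits of its base-$b$ expansion in $O(N)$ steps \citep[see][]{HS65,AB07}. \citet{BBS16} proved that the finite irrationality exponents of computable irrational numbers are exactly those upper limits of computable sequences of rationals which are at least $2$. The subsequent work of \citet{BRS18}, on effective dimension, also concerns rational approximation. Which exponents do computable numbers have in higher degrees? Does the answer depend on the running time?

Say that a sequence $(a_n)_{n\ge1}$ in $[0,\infty]$ is a \emph{computable upper limit} if there is a computable family $(a(n,j))_{n,j\ge1}$ of rational numbers with $\limsup_{j\to\infty}a(n,j)=a_n$ for every $n$. Theorem~\ref{T1} answers both questions for the whole sequence of Mahler's exponents.

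\begin{theorem}\label{T1}
Let $b\ge2$ be an integer. For any sequence $(a_n)_{n\ge1}$ in $[1,\infty]$, the following are equivalent.
\begin{enumerate}
\item Some computable transcendental number $x$ satisfies $w_n(x)=a_n$ for all $n$.
\item The sequence is a computable upper limit, and $n\le a_n\le a_{n+1}$ for all $n$.
\item Some transcendental number $x$ that is computable in real time in base $b$, and has only $O((\log N)^2)$ nonzero digits among its first $N$, satisfies $w_n(x)=w_n^*(x)=a_n$ for all~$n$.
\end{enumerate}
\end{theorem}

Once the exponents $\lambda_n$ are included, we know of no description of the joint values, even at arbitrary real numbers. We can nevertheless say exactly which of them are taken at computable numbers.

\begin{theorem}\label{T2}
Let $\omega_1,\omega_2,\dots$ be a computable list of exponents chosen among $w_1,\lambda_1,w_2,\lambda_2,\dots$, repetitions being allowed, and let $y$ be any transcendental real number. There is a computable transcendental number $x$ with $\omega_\nu(x)=\omega_\nu(y)$ for all $\nu$ if and only if $(\omega_\nu(y))_{\nu\ge1}$ is a computable upper limit.
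\end{theorem}

The list may contain all the $w_n$ and $\lambda_n$. The theorem of Becher, Bugeaud and Slaman corresponds to the list consisting of $w_1$ alone.

One direction of each theorem is short. Let $x$ be computable and transcendental, and let $(P_j)_{j\ge1}$ enumerate the integer polynomials of degree at most $n$ and height at least $2$. As $P_j(x)\ne0$, we can compute a rational number within $1/j$ of $-\log|P_j(x)|/\log H(P_j)$, uniformly in $n$ and $j$. These numbers have upper limit $w_n(x)$. The same argument applies to $\lambda_n(x)$. This proves the necessity in Theorem~\ref{T2} and the implication $1\Rightarrow2$ in Theorem~\ref{T1}. Since $3\Rightarrow1$ is trivial, two existence statements remain to be proved.

Recall that a transcendental number is an $S$-number if $w_n/n$ is bounded, a $T$-number if $w_n/n$ is always finite but unbounded, and a $U_m$-number if $m$ is the least index with $w_m=\infty$. Take in Theorem~\ref{T1} the sequence $a_n=n$, the sequence $a_n=n^2$, or the sequence equal to $n$ for $n<m$ and to $\infty$ afterwards.

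\begin{corollary}
In every base, the numbers computable in real time include $S$-numbers, $T$-numbers, and $U_m$-numbers for every $m\ge1$.
\end{corollary}

Thus no growth condition on Mahler's exponents distinguishes real-time computable transcendental numbers from the other computable ones. By contrast, a finite automaton never generates a $U_m$-number \citep{AB11}.

The first proof in \citet{BBS16} uses the lacunary series of \citet{Bug08}, whose irrationality exponents are obtained from continued fractions. We also prove Theorem~\ref{T1} with a sparse series. Its coefficients are alternately those of an algebraic function and generic, and a zero estimate takes the place of continued fractions. The proof of Theorem~\ref{T2} is independent and measure-theoretic. It combines the non-divergence estimates of \citet{KM98} and \citet{Kle08} with a priority argument. It gives no bound on the running time, and we do not know whether Theorem~\ref{T2} extends to Koksma's exponents.

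\section{Proof of Theorem~\ref{T1}}

Let $\K$ be a field of characteristic zero. For $Q\in\K(t)[X]$, we write $\deg Q$ for the largest degree \emph{in $t$} of a coefficient of $Q$, the degree of a rational function being that of its numerator minus that of its denominator. For $f\in\K[t]$ and positive integers $m,v$, let
\[
M=\{Q\in\K[t][X]:\ \deg_XQ\le m,\ \ t^v\text{ divides }Q(f)\}.
\]
This is a free $\K[t]$-module of rank $m+1$, and the determinant of any basis is a nonzero constant times $t^v$. Choose a basis $Q_0,\dots,Q_m$, of degrees $d_0\le\dots\le d_m$, for which $\sum d_i$ is least. The leading coefficients in $t$ of the $Q_i$ are linearly independent over $\K$, since a relation would allow us to lower one degree. Hence
\begin{equation}\label{red}
d_0+\dots+d_m=v,\qquad \deg\sum_i\varphi_iQ_i=\max_i(\deg\varphi_i+d_i)\quad\text{for all }\varphi_i\in\K(t).
\end{equation}
In particular, $d(f,m,v)=d_0$ is the least degree of a nonzero element of $M$. The $d_i$ are successive minima in the geometry of numbers over function fields \citep[see][]{RW17}.

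The next lemma is the classical determinant argument by which Pad\'e approximations give measures of linear independence.

\begin{lemma}\label{transfer}
Let $f\in\Z[t]$ and $m,v\ge1$. There is an integer $C$, computable from $f,m,v$, with the following property. If $T$ is a positive integer and $\xi$ is a real number with $|\xi-f(1/T)|\le T^{-v}$, then every nonzero integer polynomial $P$ of degree at most $m$ satisfies
\[
\max\big(H(P),\,T^v|P(\xi)|\big)\ge T^{d(f,m,v)}/C.
\]
\end{lemma}

\begin{proof}
Compute a basis as above with $\K=\Q$, scaled to have integer coefficients. The integer polynomials $P_i=T^{d_i}Q_i(1/T,X)$ are linearly independent. Both $H(P_i)$ and $T^v|P_i(\xi)|$ are $O(T^{d_i})$, with a computable constant. For some $i$, replacing $P_i$ by $P$ leaves a nonzero integer determinant. In this determinant, replace the column of constant terms by $T^v$ times the column of values at $\xi$, which multiplies it by $T^v$. Bounding it row by row and using \eqref{red}, we get $T^v\le C\,T^{v-d_i}\max(H(P),T^v|P(\xi)|)$.
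\end{proof}

We now come to the zero estimate. Its proof uses a principle familiar from Shidlovskii's lemma and from Harder--Narasimhan filtrations: a large gap among the $d_i$ forces the subspace below the gap to be stable under differentiation.

\begin{lemma}\label{zero}
Let $n$ and $g<A<B$ be positive integers, and let $u=1-n^2t^g$. Let $S$ be a finite set of positive integers in which $A$ and $B$ are consecutive. Suppose that any other two consecutive elements of $S\cup\{0\}$ differ by at most $g$. Let $\K=\Q(c_e:e\in S)$, where the $c_e$ are indeterminates, and let $f$ be the sum of $\sum_{e\in S}c_et^e$ and a polynomial in $\Z[t]$. Suppose that, for $A<e<B$, the coefficient of $t^e$ is the same in $f$ and in the binomial series $-u^{1/n}$. Then, for $m\ge1$ and $A<v\le\max S$,
\[
d(f,m,v)\ge\frac v\theta-mg,\qquad\text{where }\
\theta=\begin{cases}m+1&\text{if }m<n,\\ \max\big(m+1,\,B/(nA)\big)&\text{if }m\ge n.\end{cases}
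\]
\end{lemma}

\begin{proof}
Let $l$ be the least index such that $l=m$ or $d_{l+1}>d_l+g$. Then $d_0\ge d_l-mg$, so it suffices to prove that $d_l\ge v/\theta$. Let $V$ be the $\K(t)$-span of $Q_0,\dots,Q_l$. By \eqref{red}, applied to the coordinates in this basis,
\begin{equation}\label{gap}
\text{every $R\in\K(t)[X]$ with $\deg_XR\le m$, $\deg R\le d_l+g$ and $R\in M+V$ lies in $V$.}
\end{equation}
Indeed, the coordinates of index $i>l$ of such an $R$ are polynomials in $t$ of negative degree. We write a prime for $\partial/\partial X$ and a dot for $\partial/\partial t$.

\medskip
\noindent\emph{Differentiation in the coefficients.} Let $Q$ be one of $Q_0,\dots,Q_l$. Put
\[
R_0=-Q',\qquad R_e=\partial Q/\partial c_e\quad(e\in S,\ e<v),\qquad R_v=0.
\]
For each of these indices, $\deg R_e\le d_l$ and $R_e+t^eQ'\in M$. This is clear for $e=0$ and $e=v$, and otherwise follows by differentiating $Q(f)\equiv0\pmod{t^v}$ with respect to $c_e$. If two indices satisfy $0<e'-e\le g$, then $R_{e'}-t^{e'-e}R_e$ lies in $M$ and has degree at most $d_l+g$. By \eqref{gap}, $t^{-e'}R_{e'}\equiv t^{-e}R_e\pmod V$. Let $B'=\min(B,v)$. Steps of this kind lead from $0$ to $A$ and from $v$ to $B'$. Therefore
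\begin{equation}\label{chain}
Q'\equiv-t^{-A}R_A\pmod V,\qquad R_{B'}\in V.
\end{equation}

\noindent\emph{Differentiation in $t$.} Let $r\in\K[t]$ be the sum of the terms of degree at most $A$ of $f+u^{1/n}$, and put
\[
\alpha=r-u^{1/n}\in\K[[t]],\qquad P=(r-X)^n-u.
\]
Because of the indeterminates $c_A$ and $c_B$, the degree of $r$ is exactly $A$ and the order of $f-\alpha$ at $t=0$ is exactly $B$. Hence $\deg P=nA$ and $P(f)$ has order $B$. Since $u$ is squarefree and not constant, $P$ is irreducible over $\K(t)$ by Eisenstein's criterion. Also, $P(\alpha)=0$. Consider the derivation
\[
L=nu\frac{\partial}{\partial t}+\big(nu\dot r+\dot u\,(X-r)\big)\frac{\partial}{\partial X}.
\]
It preserves $\K[t][X]$ and does not increase the degree in $X$. Direct calculation gives
\begin{equation}\label{L}
LP=n\dot uP,\qquad (LR)(\alpha)=nu\,\frac{d}{dt}\big(R(\alpha)\big)\quad\text{for }R\in\K[t][X].
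\end{equation}
With $f$ in place of $\alpha$ we have
\[
(LQ)(f)=nu\,\frac{d}{dt}\big(Q(f)\big)+\psi\,Q'(f),\qquad\text{where }\ \psi=nu(\dot r-\dot f)+\dot u\,(f-r).
\]
The expression for $\psi$ vanishes when $f$ is replaced by $\alpha$, so $t\psi=t^{B'}\varphi$ with $\varphi\in\K[t]$. Thus $tLQ-\varphi t^{B'}Q'\in M$, and hence $tLQ+\varphi R_{B'}\in M$. By \eqref{chain}, this element is congruent modulo $V$ both to $tLQ$ and to
\[
nut\,\dot Q+t\dot u\,XQ'-t^{1-A}(nu\dot r-\dot ur)R_A.
\]
The last polynomial has degree at most $d_l+g$. By \eqref{gap}, $LQ\in V$. As $L$ is a derivation that preserves $\K(t)$, we conclude that $LV\subseteq V$.

\medskip
\noindent\emph{Comparison of degrees.} Let $P^j$ be the highest power of $P$ that divides every element of $V$, and let $E=(P^{-j}V)\cap\K[t][X]$. This is a free $\K[t]$-module of rank $l+1$, and it is stable under $L$ by \eqref{L}. By the choice of $j$, some $R\in E$ has $R(\alpha)\ne0$. Take one for which the order of $R(\alpha)$ is least. This order is $0$, for otherwise $LR$ would give a smaller one, by \eqref{L}. Thus $(P^jR)(f)$ has order $jB$, and the image of the map
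\[
E\longrightarrow\K[t]/(t^v),\qquad U\longmapsto(P^jU)(f),
\]
has dimension at least $\max(v-jB,0)$ over $\K$.

Since $\pm P$ is monic in $X$, the polynomials $U_i=Q_i/P^j$, for $i\le l$, belong to $E$ and form a basis of the kernel. Their degrees are $d_i-jnA\ge0$. The determinant of the $U_i$ with respect to a basis of $E$ has degree equal to the dimension of the image. It divides every maximal minor of the coefficient matrix of the $U_i$, so its degree is at most $\sum_{i\le l}\deg U_i\le(m+1)(d_l-jnA)$. Therefore
\[
d_l\ge jnA+\frac{\max(v-jB,0)}{m+1}.
\]
If $j>0$, then $m\ge n$ and $nA\ge B/\theta$. In every case, $d_l\ge(jB+\max(v-jB,0))/\theta\ge v/\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}.]
Assume property~2, with $a_n=\limsup_ja(n,j)$. Fix a computable bijection $s\mapsto(n(s),j(s))$ from $\{2,3,\dots\}$ onto the pairs of positive integers, with $n(s)\le s$. Let $p(s)$ be the integer of $[2s,s^2]$ closest to $\lfloor s\,(a(n(s),j(s))+1)\rfloor$. Then, for every $n$,
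\begin{equation}\label{ps}
\limsup_{s\to\infty,\ n(s)=n}p(s)/s=a_n+1.
\end{equation}
Define $\beta(n,k)$ by $1-(1-n^2t)^{1/n}=\sum_{k\ge1}\beta(n,k)t^k$. Then $0\le\beta(n,k)\le n^{2k}$. Moreover $\beta(n,k)$ is an integer, because $\binom{1/n}{k}$ is integral at the primes not dividing $n$, and $n^k/k!$ is integral at the others.

\medskip
\noindent\emph{The series.} Let $(s_i)_{i\ge i_0}$ be an unbounded sequence with $s_{i_0}=2$ and $s_{i+1}\in\{s_i,s_i+1\}$. Its rate of growth, and $i_0$, will be fixed below. Put $n_i=n(s_i)$, $p_i=p(s_i)$ and
\[
h_{i_0}=2^{i_0},\qquad h_{i+1}=s_i^3h_i,\qquad N_i=s_ih_i,\qquad K_i=s_i^3s_{i+1}.
\]
Then $N_{i+1}=K_ih_i$ and $s_i<n_ip_i\le s_i^3$. We shall take
\begin{equation}\label{series}
x=\sum_{i\ge i_0}\ \sum_{s_i<k\le K_i}c(i,k)\,b^{-kh_i},
\end{equation}
and we call the inner sum stage $i$. For $s_i<k<n_ip_i$, set $c(i,k)=\beta(n_i,k)$. Call the other coefficients \emph{free}, and regard them for the moment as indeterminates.

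For $i>i_0$, put $g=s_{i-1}^3$ and
\[
f_i=\sum_kc(i-1,k)\,t^k+\sum_kc(i,k)\,t^{gk}.
\]
Thus $f_i(b^{-h_{i-1}})$ is the sum of stages $i-1$ and $i$. The exponents of $f_i$ with a free coefficient are all the integers from $n_{i-1}p_{i-1}\le g$ to $A=gs_i$, and all the multiples of $g$ from $B=gn_ip_i$ to $gK_i$. Lemma~\ref{zero}, with $n=n_i$, gives
\begin{equation}\label{window}
d(f_i,m,gk)\ge g\Big(\frac{k}{\theta(m,i)}-m\Big)\qquad(1\le m\le s_i,\ \ s_i<k\le K_i),
\end{equation}
where $\theta(m,i)=m+1$ if $m<n_i$, and $\theta(m,i)=\max(m+1,p_i/s_i)$ otherwise.

\medskip
\noindent\emph{The free coefficients.} Each inequality in \eqref{window} says that the linear map $Q\mapsto Q(f_i)\bmod t^{gk}$ is injective on the polynomials with $\deg_XQ\le m$ and with $\deg Q$ less than the right-hand side. So the matrix of this map has a nonzero maximal minor, which is an integer polynomial in the free coefficients (an empty minor being $1$). Let $\Delta_i$ be the product, over all the pairs $(m,k)$, of the first such minor. It involves only stages $i-1$ and $i$, and is computable from $s_{i-1},s_i,s_{i+1}$. The inequalities \eqref{window} persist, over $\Q$, under any specialization to integers at which $\Delta_i\ne0$. Put $\Delta_{i_0}=1$.

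We specialize one stage at a time. Suppose that $\Delta_i$ is still a nonzero polynomial when the stages before $i$ have been specialized. Give the free coefficients of stage $i$ the lexicographically first integer values, between $0$ and the total degree of the original polynomial $\Delta_i\Delta_{i+1}$, for which this product remains nonzero. Such values exist, since a nonzero polynomial of degree at most $D$ cannot vanish on a grid with $D+1$ values in each coordinate. Then $\Delta_{i+1}$ is still nonzero, and the induction continues. From now on the $c(i,k)$ are non-negative integers, and \eqref{window} holds for all $i>i_0$.

\medskip
\noindent\emph{The running time.} Stage $i$ is determined, through a finite search, by $s_{i-1},\dots,s_{i+2}$ and the coefficients of stage $i-1$. Those coefficients are bounded computably in terms of $s_{i-2},\dots,s_{i+1}$. Terms of index below $i_0$ are omitted here. So, given the value of $s_i$, we can list finitely many inputs that include all the possible ones. Consequently there is a computable function $\Phi$, independent of $i_0$ and of the sequence $(s_i)$, such that $\Phi(s_i)$ exceeds each of the following:
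\begin{itemize}
\item the number of steps needed to find the coefficients of stage $i$, in base $b$, from that input;
\item the sum of these coefficients, and the number $2s_i^{2s_i^3}$;
\item the constants $C$ of Lemma~\ref{transfer} for the triples $(f_i,m,gk)$ in \eqref{window}.
\end{itemize}
Fix a machine that writes $\Phi(2),\Phi(3),\dots$ in unary. Let $s_i$ be the largest $s$ such that $\Phi(s)$ has been completely written after $i$ steps, and let $i_0$ be the first $i$ for which there is such an $s$. This sequence has the required form, $\Phi(s_i)\le i$, and $s_i$ can be found in $O(i)$ steps.

Since $h_i\ge2^i$, we have $c(i,k)\le i<b^{h_i}$. Hence the expansion of $x$ consists of $N_{i_0}$ zeros followed by the integers $c(i,k)$, each padded on the left with zeros to length $h_i$. To write stage $i$, a machine computes its coefficients in $O(i)$ steps, marks off $h_i$ cells of a work tape in $O(h_i)$ steps, and then writes each block in $O(h_i)$ steps. Thus $x$ is computable in real time. Stage $i$ has at most $i$ nonzero digits and begins after position $2^i$, which gives the bound $O((\log N)^2)$.

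\medskip
\noindent\emph{The upper bounds.} Let $x_i\in[0,1]$ be the sum of the stages before $i$, so that $b^{N_i}x_i\in\Z$. Fix $m$, and let $P$ be a nonzero integer polynomial of degree at most $m$. For $s_i\ge m$ and $s_i<k\le K_i$, apply Lemma~\ref{transfer} to $f_i$ and to the polynomial $b^{mN_{i-1}}P(X+x_{i-1})$, with
\[
T=b^{h_{i-1}},\qquad v=gk,\qquad \xi=x-x_{i-1}.
\]
This is allowed because $0\le\xi-f_i(1/T)\le b^{-N_{i+1}}\le T^{-v}$. We have $N_{i-1}\le h_i$ and $C\le i$, and the translation multiplies heights by at most $2^{m+1}$. So \eqref{window} yields, for all $i$ sufficiently large in terms of $m$,
\begin{equation}\label{measure}
\max\big(H(P),\,b^{kh_i}|P(x)|\big)\ge b^{(k/\theta(m,i)-2m-1)h_i}\qquad(s_i<k\le K_i).
\end{equation}
For $k=K_i$ the right-hand side tends to infinity with $i$, as $\theta(m,i)\le s_i+1$. Hence $P(x)\ne0$, and $x$ is transcendental.

Suppose that $a_m$ is finite, and let $\Theta>a_m+1$. By \eqref{ps} and the inequalities in property~2, $\limsup_i\theta(m,i)\le a_m+1$. Since $k>s_i\to\infty$, the right-hand side of \eqref{measure} is eventually at least $b^{kh_i/\Theta}$. The positions $kh_i$ in \eqref{series} form an increasing sequence in which the ratio of consecutive terms tends to $1$. Given $P$ of large height, let $N$ be the first position with $b^{N/\Theta}>H(P)$. Then $b^N=H(P)^{\Theta+o(1)}$, and \eqref{measure} gives
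\[
|P(x)|\ge b^{N/\Theta-N}=H(P)^{1-\Theta+o(1)}.
\]
Therefore $w_m(x)\le a_m$.

\medskip
\noindent\emph{The lower bounds.} Fix $n$. For each $i$ with $n_i=n$, let
\[
\alpha_i=x_i+\sum_{k>s_i}\beta(n,k)\,b^{-kh_i}=r_i-(1-n^2b^{-h_i})^{1/n}.
\]
Here $0\le r_i\le2$ and $b^{N_i}r_i\in\Z$. So $\alpha_i$ is a root of the integer polynomial $b^{nN_i}((r_i-X)^n-1+n^2b^{-h_i})$. It has degree at most $n$ and, by Gelfond's inequality for the height of a factor, height $O_n(b^{ns_ih_i})$. The series for $x$ and $\alpha_i$ have the same terms before position $np_ih_i$. Both remainders lie between $0$ and $b^{-(np_i-1)h_i}$; for $\alpha_i$ this follows from $\beta(n,k)\le n^{2k}$ and $2n^{2np_i}\le i<b^{h_i}$. Hence
\[
0<|x-\alpha_i|\le b^{-(np_i-1)h_i}.
\]
The $\alpha_i$ take infinitely many values, and $s_i$ runs through all the integers from $2$ on. So \eqref{ps} gives
\[
w_n^*(x)+1\ge\limsup_{i\to\infty,\ n_i=n}\frac{np_i-1}{ns_i}=a_n+1.
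\]
Together with $w_n^*(x)\le w_n(x)\le a_n$, this completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T2}}

The algorithm cannot consult $y$. Instead it searches for intervals whose points imitate $y$ over a finite range of heights, and $y$ serves only to prove that enough searches succeed. We first express the exponents by means of lattices.

For a real $(m+1)\times(m+1)$ matrix $G$ of determinant $\pm1$, let $G^*$ be its inverse transpose, and let $2^{-\delta(G)}$ be the least supremum norm of a nonzero vector of $G\Z^{m+1}$. Write $\cov$ for the covolume of a discrete subgroup in its real span. By Minkowski's theorem and duality, $\delta(G)\ge0$, and every primitive subgroup $\Gamma\subseteq\Z^{m+1}$ of rank $\kappa$ satisfies
\begin{equation}\label{cov}
\cov(G\Gamma)\gg2^{-\kappa\delta(G)},\qquad \cov(G^*\Gamma^\perp)=\cov(G\Gamma).
\end{equation}
Identify the polynomials of degree at most $m$ with $\R^{m+1}$, and write $P^{[j]}=P^{(j)}/j!$. For $x\in[0,1]$ and an integer $\sigma\ge0$, let $G_m(x,\sigma)$ be the matrix of
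\[
P\longmapsto2^{-\sigma/(m+1)}\big(2^\sigma P(x),P^{[1]}(x),\dots,P^{[m]}(x)\big).
\]
Let $\delta_\nu(x,\sigma)$ be $\delta(G_m(x,\sigma))$ if $\omega_\nu=w_m$, and $\delta(G_m(x,\sigma)^*)$ if $\omega_\nu=\lambda_m$. Put $e_\nu(x)=\limsup_{\sigma}\delta_\nu(x,\sigma)/\sigma$. Up to bounded factors, the vectors of the two lattices have norms
\[
2^{-\sigma/(m+1)}\max\big(H(P),2^\sigma|P(x)|\big)\quad\text{and}\quad
2^{\sigma/(m+1)}\max\big(2^{-\sigma}|q|,\max_{1\le j\le m}|qx^j-p_j|\big).
\]
Balancing the two terms gives, for transcendental $x$, the standard formulas \citep[see][]{SS09}
\begin{equation}\label{dani}
e_\nu(x)=\frac1{m+1}-\frac1{w_m(x)+1}\qquad\text{or}\qquad e_\nu(x)=\frac m{m+1}-\frac1{\lambda_m(x)+1},
\end{equation}
respectively.

In statements about the indices $\nu\le k$, the implied constants and the positive constant $\eta$ depend only on $k$ and can be computed from it. Taylor's formula shows that
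\begin{equation}\label{lip}
\delta_\nu(x,\sigma)=\delta_\nu(x',\sigma)+O(1)\qquad\text{if }|x-x'|\le2^{-\sigma}.
\end{equation}
By a dyadic interval we mean an interval $J=[j2^{-\tau},(j+1)2^{-\tau}]$ contained in $[0,1]$. We write $\tau(J)=\tau$, $|J|=2^{-\tau}$ and
\[
\delta_\nu(J,\sigma)=\min_{x\in J}\delta_\nu(x,\sigma).
\]
The following is the case of polynomial maps in \citet[Theorem~2.2]{Kle08}, where the constants are effective.

\begin{lemma}[Quantitative non-divergence]\label{nondiv}
Let $G(z)$ be an $(m+1)\times(m+1)$ matrix of determinant $\pm1$ whose entries are real polynomials of degree at most $D$. Let $J$ be a bounded interval and $F\ge0$. Suppose that $\sup_{z\in J}\cov(G(z)\Gamma)\ge2^{-\kappa F}$ for every primitive subgroup $\Gamma$ of every rank $\kappa\ge1$. Then, for $t\ge0$, the set of $z\in J$ with $\delta(G(z))>F+t$ has measure at most $C2^{-\eta t}|J|$, where the positive constants $C$ and $\eta$ are computable from $m$ and $D$.
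\end{lemma}

\begin{lemma}\label{typical}
Let $J$ be a dyadic interval, $\nu\le k$ and $\sigma\ge0$.
\begin{enumerate}
\item The set of $x\in J$ with $\delta_\nu(x,\sigma)>\delta_\nu(J,\sigma)+\sqrt\sigma$ has measure $O(2^{-\eta\sqrt\sigma}|J|)$.
\item We have $\delta_\nu(J,\sigma)=O(1+\tau(J))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first relation in \eqref{cov}, at a point where the minimum is attained, allows us to apply Lemma~\ref{nondiv} with $F=\delta_\nu(J,\sigma)+O(1)$. This proves~1.

Let $\Gamma$ have rank $\kappa$. The minor formed by the first $\kappa$ coordinates of a basis of $G_m(x,\sigma)\Gamma$ is $2^{\sigma-\kappa\sigma/(m+1)}\ge1$ times a normalized Wronskian. The latter is a nonzero integer polynomial in $x$ of bounded degree, so its supremum in absolute value on $J$ is $\gg|J|^{O(1)}$. By \eqref{cov}, the same bound holds for the covolumes in the dual lattice. Hence Lemma~\ref{nondiv} applies with $F=O(1+\tau(J))$, and~2 follows on taking for $t$ a large constant.
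\end{proof}

The next lemma is the main step. It places a copy of $y$ in a given interval without creating good approximations at intermediate heights.

\begin{lemma}\label{glue}
There is an integer $\tau_k$, computable from $k$, with the following property. Let $I$ be a dyadic interval with $\tau(I)\ge\tau_k$, let $\rho\ge\tau(I)^3$ be an integer, and let $y\in[0,1]$. Then there is $x\in I$ such that, for every $\nu\le k$,
\begin{enumerate}
\item $\delta_\nu(x,\sigma)\le\delta_\nu(I,\sigma)+2\sqrt\sigma$ \ for $\tau(I)\le\sigma\le2\rho$;
\item $\delta_\nu(x,\sigma)\le\max_{0\le\sigma'\le\sigma}\delta_\nu(y,\sigma')+2\sqrt\sigma$ \ for $\sigma\ge2\rho$;
\item $\delta_\nu(x,\sigma)\ge\delta_\nu(y,\sigma)-O(\rho)$ \ for all $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Q=2^\rho$, and consider the reduced fractions $p/q$ in the middle half of $I$ with $Q\le q<2Q$. Their number is a positive constant times $|I|Q^2$, up to an error $O(Q\log Q)$, and so is $\gg|I|Q^2$. For each of them, choose integers $p',q'$ with $pq'-p'q=1$ and $q\le q'<2q$, and put
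\[
x=\frac{py+p'}{qy+q'},\qquad z=\frac{q}{qy+q'}\in[1/3,1].
\]
Then $|x-p/q|\le Q^{-2}$, so $x\in I$. Distinct fractions $p/q$ give distinct fractions $q'/q$. Hence the points $z$, like the points $p/q$, are at mutual distances $\gg Q^{-2}$. We show that 3 always holds, and that each of 1 and 2 fails for less than half of the fractions if $\tau_k$ is large.

If 1 fails at $\sigma$, then by \eqref{lip} an interval of length $\gg Q^{-2}$ around $p/q$ lies in the exceptional set of Lemma~\ref{typical}. So 1 fails for $O(|I|Q^2\sum_{\sigma\ge\tau_k}2^{-\eta\sqrt\sigma})$ fractions, as required.

Let $m$ be the degree to which $\omega_\nu$ refers. The substitution
\[
R(Y)=(qY+q')^mP\Big(\frac{pY+p'}{qY+q'}\Big)
\]
permutes the integer polynomials of degree at most $m$. Put $R_\sharp(U)=U^mR(y+1/U)$. Expanding $R$ at $y$ and $P$ at $x$, we find
\begin{equation}\label{sharp}
R_\sharp(U)=\sum_{j=0}^mR^{[j]}(y)\,U^{m-j}=\sum_{j=0}^m(qy+q')^{m-2j}P^{[j]}(x)\,(U+z)^{m-j}.
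\end{equation}
For arbitrary $z\in[0,2]$, let $\widetilde G(z,\sigma)$ be the matrix, of determinant $1$, of
\[
R\longmapsto2^{-\sigma/(m+1)}\Big(2^\sigma Q^{-m}R(y),\ \big(Q^{2j-m}R_\sharp^{[m-j]}(-z)\big)_{1\le j\le m}\Big).
\]
We record three of its properties. First, if $x$ and $z$ come from the same fraction, then $\widetilde G(z,\sigma)\Z^{m+1}$ is the image of $G_m(x,\sigma)\Z^{m+1}$ under a diagonal matrix with entries $\asymp1$. This follows from \eqref{sharp} and $qy+q'\asymp Q$. Second, $\widetilde G(z,\sigma)G_m(y,\sigma)^{-1}$ and its inverse are lower triangular with entries $O(Q^m)$. These two properties prove~3. Third, $\widetilde G(z',\sigma)\widetilde G(z,\sigma)^{-1}$ is lower triangular unipotent, and its $(j,i)$ entry is $O((Q^2|z-z'|)^{j-i})$. So it is bounded, together with its inverse, when $|z-z'|\le Q^{-2}$.

We claim that, for every primitive subgroup $\Gamma$ of rank $\kappa\ge1$, there is an integer $\sigma'\in[0,\sigma]$ with
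\begin{equation}\label{claim}
\sup_{0\le z\le2}\cov(\widetilde G(z,\sigma)\Gamma)\gg\cov(G_m(y,\sigma')\Gamma).
\end{equation}
Apply $R\mapsto R_\sharp$ to a basis of $\Gamma$. After a real change of basis of determinant $1$, we obtain polynomials $S_1,\dots,S_\kappa$ such that $S_2,\dots,S_\kappa$ have degree less than $m$. Let $c$ be the coefficient of $U^m$ in $S_1$. Using Euclidean norms, put
\[
W=|S_1\wedge\dots\wedge S_\kappa|,\qquad W_0=|c|\,|S_2\wedge\dots\wedge S_\kappa|\le W.
\]
By \eqref{sharp},
\[
\cov(G_m(y,\sigma')\Gamma)\asymp2^{-\kappa\sigma'/(m+1)}\max(W,2^{\sigma'}W_0).
\]
For any real polynomials of degree at most $m$, the supremum on $[-2,0]$ of the absolute value of their Wronskian is $\gg$ the norm of their exterior product. To see this, reduce to an orthonormal family and use compactness, the Wronskian of independent polynomials being nonzero. The constant is computable, as the minimum of a semialgebraic function. Now consider two minors of $\widetilde G(z,\sigma)\Gamma$: the one formed by the last $\kappa$ coordinates, and the one formed by the first coordinate and the last $\kappa-1$. They are multiples of the Wronskians at $-z$ of $S_1,\dots,S_\kappa$ and of $S_2,\dots,S_\kappa$. Hence the left-hand side of \eqref{claim} is
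\[
\gg2^{-\kappa\sigma/(m+1)}\max\big(Q^{\kappa(m+1-\kappa)}W,\ 2^\sigma Q^{(\kappa-1)(m+2-\kappa)-m}W_0\big).
\]
If $2\le\kappa\le m+1$, both exponents of $Q$ are non-negative, and we take $\sigma'=\sigma$. If $\kappa=1$, we take $\sigma'=\max(0,\sigma-2m\rho)$. The bound is then $Q^m2^{-\sigma/(m+1)}\max(W,2^{\sigma'}W_0)$, and $Q^m\ge2^{(\sigma-\sigma')/(m+1)}$. This proves \eqref{claim}.

By \eqref{claim} and \eqref{cov}, Lemma~\ref{nondiv} applies on $[0,2]$ with $F=\max_{\sigma'\le\sigma}\delta_\nu(y,\sigma')+O(1)$. We apply it to $\widetilde G(z,\sigma)$ if $\omega_\nu=w_m$, and to $\widetilde G(z,\sigma)^*$ if $\omega_\nu=\lambda_m$. If 2 fails at $\sigma$ for some fraction, the first and third properties above show that an interval of length $\gg Q^{-2}$ around its point $z$ lies in the exceptional set for $t=\sqrt\sigma$. So 2 fails for $O(Q^2\sum_{\sigma\ge2\rho}2^{-\eta\sqrt\sigma})$ fractions. Since $\rho\ge\tau(I)^3$, this is an arbitrarily small multiple of $2^{-\tau(I)}Q^2$ when $\tau_k$ is large.
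\end{proof}

We enlarge $\tau_k$ so that it is non-decreasing in $k$, so that $\tau_k\ge4k^2$, and so that the exceptional sets of Lemma~\ref{typical}, for all $\nu\le k$ and $\sigma\ge\tau_k$, cover at most half of $J$. A \emph{$k$-interval} is a dyadic interval $I$ with $\tau(I)\ge\tau_k$ and
\[
\delta_\nu(I,\sigma)\le\sigma/k\qquad(\nu\le k,\ \sigma\ge\tau(I)).
\]
Every $(k+1)$-interval is a $k$-interval.

This condition, and the similar ones below, are decidable. Indeed, only a computable finite set of integer vectors can give a lattice vector of norm at most $1$ at a given $\sigma$. So $2^{-\delta_\nu(J,\sigma)}$ is a real algebraic number that can be found by Tarski's decision procedure. Moreover, for rational $\varepsilon>0$, Lemma~\ref{typical} shows that $\delta_\nu(J,\sigma)\le\varepsilon\sigma$ for all $\sigma$ beyond a computable bound.

\begin{lemma}\label{next}
Given a dyadic interval $J$ and $s\ge1$, one can compute an $(s+1)$-interval $J^{(s)}\subsetneq J$ that omits the $s$-th real algebraic number of a fixed effective enumeration and satisfies
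\[
\delta_\nu(J^{(s)},\sigma)\le\delta_\nu(J,\sigma)+\sigma/s\qquad(\nu\le s,\ \sigma\ge\tau_s).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{typical} and the Borel--Cantelli lemma, almost every $x\in J$ has $e_\nu(x)=0$ for all $\nu$. By the choice of $\tau_s$, we can take such an $x$ that is transcendental and satisfies $\delta_\nu(x,\sigma)\le\delta_\nu(J,\sigma)+\sqrt\sigma$ for all $\nu\le s$ and $\sigma\ge\tau_s$. Every sufficiently short dyadic interval containing $x$ has the stated properties. As these are decidable, a search finds one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}.]
Suppose that $(\omega_\nu(y))_{\nu\ge1}$ is a computable upper limit. After an integer translation, we may assume that $y\in[0,1]$. Put $e_\nu=e_\nu(y)\in[0,1)$. By \eqref{dani}, there is a computable family of rationals $e(\nu,s)$ with $\limsup_se(\nu,s)=e_\nu$, and it suffices to compute a transcendental $x\in[0,1]$ with $e_\nu(x)=e_\nu$ for all $\nu$.

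A \emph{requirement} is a triple $(k,\nu,r)$ with $1\le\nu\le k$ and $r=(r_1,\dots,r_k)\in\{1/k,2/k,\dots,1\}^k$. A dyadic interval $J\subseteq I$ \emph{meets it in $I$} if
\begin{align}
&\delta_\mu(J,\sigma)\le(r_\mu+1/k)\,\sigma\qquad(\mu\le k,\ \sigma\ge\tau(I)),\label{m1}\\
&\delta_\nu(J,\tau(J))\ge(r_\nu-3/k)\,\tau(J).\label{m2}
\end{align}
The requirement is \emph{correct} if $e_\mu<r_\mu\le e_\mu+1/k$ for all $\mu\le k$. There is a correct requirement for every pair $\nu\le k$.

Each correct requirement has the following property.
\begin{quote}
$(*)$ There is an infinite set $\mathcal T$ of positive integers such that, for every $k$-interval $I$ and every $\tau\in\mathcal T$ with $\tau\ge\tau(I)^6$, some $J$ with $\tau(J)=\tau$ meets the requirement in~$I$.
\end{quote}
Indeed, let $\mathcal T$ consist of the $\tau$ with $\delta_\nu(y,\tau)\ge(e_\nu-1/k)\tau$ that are sufficiently large in terms of $y$ and $k$. Apply Lemma~\ref{glue} with $\rho=\lfloor\sqrt\tau\rfloor$, and let $J\subseteq I$ be a dyadic interval of length $2^{-\tau}$ containing the resulting point. For $\sigma\le2\rho$, inequality \eqref{m1} follows from part~1 of the lemma, because $\sigma/k+2\sqrt\sigma\le2\sigma/k$. For $\sigma\ge2\rho$ it follows from part~2, because $\delta_\mu(y,\sigma')-r_\mu\sigma'$ is bounded above and $\rho$ is large. Finally, part~3 and \eqref{lip} give $\delta_\nu(J,\tau)\ge(e_\nu-1/k)\tau-O(\sqrt\tau)$, whence \eqref{m2}.

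List the requirements as $\mathcal R_1,\mathcal R_2,\dots$ in order of increasing $k$. There are finitely many for each $k$, and the parameter $k$ of $\mathcal R_j$ is at most $j$. Say that $\mathcal R_j=(k,\nu,r)$ is \emph{enabled at step $s$} if, for every $\mu\le k$, there is $s'$ with $j\le s'\le s$ and $e(\mu,s')>r_\mu-2/k$. A correct requirement is enabled from some step on. We compute nested intervals $I_s$, where $I_s$ is an $s$-interval.
\begin{enumerate}
\item[] \emph{Initial step.} Let $I_1=[0,1]^{(1)}$.

\item[] \emph{Step $s\ge1$.} Take $I_s^{(s)}$ as a first candidate for $I_{s+1}$. Examine $\mathcal R_s,\mathcal R_{s-1},\dots,\mathcal R_1$ in this order, skipping those that are not enabled or have acted at an earlier step. When $\mathcal R_j$ is examined and the current candidate is $I'$, test whether some $J$ with $\tau(J)\le\tau(I')^6$ meets $\mathcal R_j$ in $I_s$. If so, take the first such $J$ and replace the candidate by $J^{(s)}$. Let $I_{s+1}$ be the final candidate. The last requirement to have made a replacement, if there is one, is said to \emph{act} at step $s$.
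\end{enumerate}
Every step terminates. The common point $x$ of the intervals $I_s$ is computable and, by Lemma~\ref{next}, transcendental.

We first show that $e_\mu(x)\le e_\mu$ for each $\mu$. Let $s$ be large and $\tau(I_s)\le\sigma\le\tau(I_{s+1})$. Write $I_{s+1}=J^{(s)}$, as in the construction. By \eqref{lip} and Lemma~\ref{next},
\[
\delta_\mu(x,\sigma)\le\delta_\mu(J,\sigma)+\sigma/s+O_\mu(1).
\]
If no requirement acts at step $s$, then $J=I_s$ and $\delta_\mu(J,\sigma)\le\sigma/s$. Suppose that $\mathcal R_j=(k,\nu,r)$ acts. Each requirement acts at most once, so $j$ and $k$ tend to infinity with $s$. Since $\mathcal R_j$ is enabled, \eqref{m1} gives
\[
\delta_\mu(J,\sigma)/\sigma\le3/k+\sup_{s'\ge j}e(\mu,s'),
\]
and the right-hand side tends to $e_\mu$. Hence $e_\mu(x)\le e_\mu$.

Next we show that every correct requirement $\mathcal R_j$ acts. Suppose that it does not. Then, at every sufficiently late step $s$, it is enabled and none of $\mathcal R_1,\dots,\mathcal R_j$ acts. So none of them makes a replacement, and the candidate when $\mathcal R_j$ is examined is already $I_{s+1}$. By $(*)$, the set $\mathcal T$ has no element in $[\tau(I_s)^6,\tau(I_{s+1})^6]$. These ranges cover all large integers, whereas $\mathcal T$ is infinite. This is a contradiction.

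Finally, fix $\nu$. For each $k\ge\nu$, the correct requirement $(k,\nu,r)$ acts at some step $s$, through an interval $J$ that contains $x$. By \eqref{m2},
\[
\delta_\nu(x,\tau(J))\ge(e_\nu-3/k)\,\tau(J).
\]
Different requirements act at different steps, so $\tau(J)\ge\tau(I_s)$ tends to infinity with $k$. Therefore $e_\nu(x)\ge e_\nu$, and the proof is complete.
\end{proof}

\end{document}
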